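\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ud}{\,{\rm d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\title{A second singular flow for every point force,\\ and the sharp logarithmic threshold,\\ in the stationary Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Landau solutions are the classical stationary flows driven by a point force in three dimensions. We show that every point force also admits a local solution of a different kind, and we find its exact leading term: two opposite Landau jets of strength $16\pi\log(1/|x|)$. This rate is optimal in the symmetry class of the force-free example, where every singularity of size $|x|^{-1}\log^\alpha(1/|x|)$ with $\alpha<1$ is removable.
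\end{abstract}

\section{Introduction}

A steady viscous incompressible flow driven by a point force of strength $b\in\R$ satisfies
\begin{equation}\label{NS}
-\Delta u+\dv(u\otimes u)+\nabla p=b\,\delta_0e_1,\qquad \dv u=0 .
\end{equation}
Let $\rho=(x_2^2+x_3^2)^{1/2}$, let $e_\rho=\nabla\rho$ and $e_\vartheta=e_1\times e_\rho$. Landau \cite{Lan} found the solutions
\begin{equation}\label{Landau}
v_c=\curl\Big(\frac{2\rho\,e_\vartheta}{c|x|-x_1}\Big),\qquad |c|>1,
\end{equation}
whose force is (see \cite{CK})
\[
b(c)=\frac{8\pi c}{3(c^2-1)}\Big(2+6c^2-3c(c^2-1)\log\frac{c+1}{c-1}\Big).
\]
Every $b\ne0$ occurs exactly once. As $|c|\to1$, the flow becomes a thin and fast jet.

Several results suggest that \eqref{Landau} is the only way in which a flow can respond to a point force. Karch and Pilarczyk \cite{KP} proved that, for large $|c|$, the solution $v_c$ attracts its finite-energy perturbations which obey an energy inequality; see \cite{LZZ,BW} for other spaces. \v Sver\'ak \cite{Sv} showed that there are no other nonzero $(-1)$-homogeneous solutions smooth off the origin. Miura and Tsai \cite{MT} proved that an isolated singularity with $|u|\le C/|x|$ and small $C$ has a Landau solution as its leading term. Whether Landau solutions are the only ones for large $C$ is a well-known open question; see \cite{Sv,KT,SZ}. Finally, after the work in \cite{DE,Sh,ChK}, Kim and Kozono \cite{KK} obtained the following criterion, which we shall use: \emph{a smooth solution in a punctured ball extends smoothly to its centre if $u\in L^3$ or $u=o(1/|x|)$.}

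In this work we ask what happens beyond the bound $C/|x|$. We show that one logarithm is enough for the force to stop determining the singularity. For every $b$, we construct a solution of \eqref{NS} in a ball which is smooth off the origin and is not asymptotic to any Landau solution. We also prove, with no smallness assumption, that a smaller power of the logarithm is not enough in the natural symmetry class of the example with $b=0$.

Other singular stationary flows are known. Solutions singular along rays or lines are studied in \cite{LLY,BP}. Convex integration gives nontrivial distributional solutions \cite{CH}, even unforced ones in $L^2(\R^3)$ \cite{Zh}. Our solutions have a single singular point and an explicit profile. The underlying mechanism is due to Schneider \cite{Sch}, who showed by formal asymptotics that a laminar jet issuing from a wall slowly loses momentum through the flow it entrains.

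\textbf{Notation.} $B_r$ is the ball of radius $r$ centred at the origin. We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, where $C$ does not depend on the point or on the small parameter $\ve$ introduced below. We write $f\asymp g$ if $f\lesssim g\lesssim f$. Integrals without a differential are taken in the variable $y\in\R$ of Section \ref{s:flux}, unless a domain in space is indicated.

\section{Results and comments}

Define the explicit field
\begin{equation}\label{U}
U(x)=v_{c(|x|)}(x)+v_{-c(|x|)}(x),\qquad c(r)^2=1+\frac{4}{3\log(1/r)},\quad c(r)>1 .
\end{equation}
It consists of two opposite Landau jets, and $b(c(r))\sim16\pi\log(1/r)$ as $r\to0$.

\begin{theorem}\label{th:ex}
For every $b\in\R$ there is a distributional solution $(u,p)$ of \eqref{NS} in $B_1$ which is smooth in $B_1\setminus\{0\}$, axisymmetric and without swirl, and satisfies
\begin{equation}\label{asym}
|u(x)-U(x)|\le C\Big(\log\frac1{|x|}\Big)^{-1/4}|U(x)|
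\end{equation}
for all small $x\neq0$. In particular,
\begin{equation}\label{six}
\max_{|x|=r}|u(x)|=\big(6+o(1)\big)\frac{\log(1/r)}{r}\qquad\text{as } r\to0 .
\end{equation}
\end{theorem}

Thus the leading term does not depend on the force. The force is only the bounded difference between the strengths of two unbounded jets.

We say that $u$ belongs to the class $\mathcal S$ if it is axisymmetric about the $x_1$-axis, has no swirl, is invariant under the reflection $x_1\mapsto-x_1$, and satisfies $x_1\,e_\vartheta\cdot\curl u\ge0$. In this class, the rate \eqref{six} is the exact threshold.

\begin{theorem}\label{th:rem}
Let $u\in\mathcal S$ be a smooth solution of the unforced system in $B_1\setminus\{0\}$. If
\begin{equation}\label{alpha}
|u(x)|\le \frac{C_0}{|x|}\Big(1+\log\frac1{|x|}\Big)^{\alpha}
\end{equation}
for some $C_0>0$ and $0\le\alpha<1$, then $u$ extends smoothly to the origin. This fails for $\alpha=1$: for $b=0$, the solution in Theorem \ref{th:ex} can be taken in $\mathcal S$.
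\end{theorem}

\begin{corollary}\label{cor}
The solutions in Theorem \ref{th:ex} belong to $L^q_{loc}(B_1)$ for all $q<3$ and to $W^{1,q}_{loc}(B_1)$ for all $q<3/2$, but not to weak $L^3$ near the origin. Hence, for every $|c|>1$, the singularity of $v_c$ is not the only one with the force $b(c)$ in these spaces.
\end{corollary}

Let us state the limits of these results. They are local. They do not decide the question of large $C$ mentioned above, except in the class $\mathcal S$. They do not contradict \cite{KP}, because $\nabla(u-v_c)\notin L^2$.

The constant $16\pi$ has a simple origin. Away from the axis, two thin opposite jets induce the line sink $-4e_\rho/\rho$, whose pressure is $-8/\rho^2$. Acting on the plane $x_1=0$, this pressure takes from each jet the momentum $16\pi$ per unit of $\log r$. So the jets must grow at this rate towards the origin.

The main difficulty is that the Reynolds number tends to infinity at the singular point, where the perturbative arguments of \cite{KP,MT} do not apply. In Section \ref{s:lin} we invert the linearized operator uniformly in the Reynolds number. The key is to take the relative variation of $\Omega/\chi^3$ as an unknown, with $\chi,\Omega$ as in \eqref{chi}. This ratio is constant on each Landau solution, and the large convective terms then drop out of the energy identity. The rest of the construction follows the usual pattern of a Lyapunov--Schmidt reduction. Theorem \ref{th:rem} rests on the monotonicity of the momentum of one jet; a time-dependent analogue of this monotonicity, for anti-parallel vortex rings, appears in \cite{CJ}.

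\section{Momentum flux and pairs of Landau solutions}\label{s:flux}

Put $z=x_1$ and $r=|x|$. We consider fields
\begin{equation}\label{chi}
u=\curl(\rho\chi e_\vartheta)=(2\chi+\rho\chi_\rho)e_1-\rho\chi_ze_\rho,\qquad \curl u=\rho\Omega e_\vartheta,\qquad \Omega=-\Delta_5\chi .
\end{equation}
Here $\Delta_5=\partial_z^2+\partial_\rho^2+3\rho^{-1}\partial_\rho$, and we regard $\chi$ and $\Omega$ as functions on $\R^5=\R\times\R^4$. It is classical that
\begin{equation}\label{vort}
\curl(-\Delta u+u\cdot\nabla u)=\rho\,(u\cdot\nabla\Omega-\Delta_5\Omega)\,e_\vartheta .
\end{equation}
Thus $u$ solves the system in a punctured ball, with some pressure, if and only if $\Delta_5\Omega=u\cdot\nabla\Omega$. Introduce
\begin{gather*}
t=\log r,\qquad \mu=z/r=\tanh y,\qquad S=1-\mu^2,\\
V=(F,W)=(Sr\chi,\;r^3\Omega),\qquad a=F_y/S,\qquad Z=F+F_t .
\end{gather*}
Then $\mu_y=S$ and $S_y=-2\mu S$. The radial and polar components of $ru$ are $-a$ and $-Z/\sqrt S$. The equations become $E_1(V)=E_2(V)=0$, where
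\begin{align*}
E_1(V)&=a_y+Z_t+SW,\\
E_2(V)&=S(W_{tt}-3W_t)+W_{yy}-2\mu W_y+F_y(W_t-3W)-ZW_y .
\end{align*}
More precisely, $E_2=Sr^5(\Delta_5\Omega-u\cdot\nabla\Omega)$. The system is invariant under the reflection $V(t,y)\mapsto-V(t,-y)$. Define
\begin{align*}
P&=S^2(W_t-3W+aW)+2SaZ+\mu Z^2-\mu Sa^2,\\
R&=S(W_y-ZW+a^2)+2\mu aZ-Z^2,\qquad\qquad \M_\pm(V)=\mp\int_{\pm y>0}P .
\end{align*}
The reflection exchanges the fluxes $\M_+$ and $\M_-$.

\begin{lemma}\label{l:flux}
Let $F\in H^2_{loc}$, $W\in H^1_{loc}$ and $E_1(V)=0$. Then $SE_2=P_t+R_y$. If, moreover, $\chi$ is smooth near the axis, then
\begin{equation}\label{balance}
\frac{\ud}{\ud t}\M_\pm=\mp\int_{\pm y>0}SE_2\;-\;R(t,0).
\end{equation}
\end{lemma}

\begin{proof}
Since $Z_y=S(a+a_t)$, the product rule gives
\[
SE_2=\partial_t\big[S^2(W_t-3W+aW)\big]+\partial_y\big[S(W_y-ZW)\big]-2SW(Sa+\mu Z).
\]
By $E_1=0$, the last term equals
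\[
2(a_y+Z_t)(Sa+\mu Z)=\partial_t\big[2SaZ+\mu Z^2-\mu Sa^2\big]+\partial_y\big[Sa^2+2\mu aZ-Z^2\big].
\]
Smoothness near the axis gives $R\to0$ as $|y|\to\infty$, and \eqref{balance} follows.
\end{proof}

\begin{lemma}\label{l:force}
Let $u\in L^2_{loc}(B_1)$ be a smooth solution in $B_1\setminus\{0\}$ of the form \eqref{chi}. Then $b=\pi(\M_+-\M_-)$ is constant, and $u$ solves \eqref{NS} in $B_1$ with this $b$.
\end{lemma}

\begin{proof}
The constancy follows from \eqref{balance}. A cut-off at the origin shows that $\dv u=0$ in $B_1$. For a solenoidal $\varphi\in C_c^\infty(B_1)$, put
\[
\mathcal J(\varphi)=-\int_{B_1}(u\cdot\Delta\varphi+u\otimes u:\nabla\varphi).
\]
If $\varphi(0)=0$, then $\varphi=\curl\Psi$ near $0$ with a smooth $\Psi=O(r^2)$. Cutting $\Psi$ off at the scale $\delta$, we get $\mathcal J(\varphi)\lesssim\int_{B_\delta}(|u|/\delta+|u|^2)\to0$. So $\mathcal J(\varphi)$ depends only on $\varphi(0)$, and by axisymmetry it is a multiple of $\varphi_1(0)$.

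Take $\varphi=\frac12\curl(\rho\,\eta(t)e_\vartheta)$, with $\eta=1$ for $t\le-2$ and $\eta=0$ for $t\ge-1$, so that $\varphi=e_1$ near $0$. Cutting $\chi$ off in $\{t\le-3\}$ does not change $\mathcal J(\varphi)$. For the cut-off field, \eqref{vort} and Lemma \ref{l:flux} give
\[
\mathcal J(\varphi)=-\pi\iint\eta\,SE_2\ud y\ud t=\pi\iint\eta'P\ud y\ud t=\pi(\M_+-\M_-).
\]
De Rham's theorem provides the pressure.
\end{proof}

Now let $0<\ve<1/4$ and $c=\sqrt{1+\ve}$. We use the functions
\[
D=S+\ve,\qquad \theta=S/D,\qquad \kappa=\ve/D,\qquad A=32\ve/D^3 .
\]
They satisfy
\begin{gather*}
\theta+\kappa=1,\qquad \kappa_y=2\mu\kappa\theta,\qquad A_y=6\mu\theta A,\qquad S\kappa=\ve\theta,\qquad \ve SA=32\kappa^2\theta,\\
\int\kappa\theta\lesssim1,\qquad\int\theta\lesssim|\log\ve| .
\end{gather*}
The cores of the two jets are the regions where $S\asymp\ve$. The solutions $v_{\pm c}$ correspond to $F^\pm=\pm2S/(c\mp\mu)$ and $W^\pm=\pm4\ve/(c\mp\mu)^3$. Their sum $U_\ve=v_c+v_{-c}$ corresponds to $V_\ve=(F_\ve,W_\ve)$, where
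\begin{equation}\label{pair}
F_\ve=4\mu\theta,\qquad \partial_yF_\ve=4S\theta-8\mu^2\kappa\theta,\qquad W_\ve=A\gamma,\qquad\gamma=\mu\Big(1+\frac{3\ve-S}4\Big).
\end{equation}

We measure a perturbation $\Phi=(f,w)$ and a right-hand side $k=(g,h)$, at a fixed $t$, by
\begin{align*}
|\Phi|_\ve^2&=\ve\int S^{-1}\big(|f|^2+|f_y|^2+|f_{yy}|^2+S|f_t|^2+S|f_{ty}|^2+S^2|f_{tt}|^2\big)\\
&\quad+\int SD^3\big(|w|^2+|w_y|^2+S|w_t|^2\big),\\
[k]_\ve^2&=\ve\int|g|^2+\int SD^3|h|^2 .
\end{align*}
Comparable values of $\ve$ give equivalent norms. The one-dimensional Sobolev inequality yields
\begin{equation}\label{sup}
|f|+|f_y|\lesssim\ve^{-\frac12}S^{\frac12}|\Phi|_\ve,\qquad |f_t|\lesssim\ve^{-\frac12}|\Phi|_\ve,\qquad |w|\lesssim S^{-\frac12}D^{-\frac32}|\Phi|_\ve .
\end{equation}
We also describe $\Phi$ by the unknowns $(\xi,q)$, defined by
\begin{equation}\label{xiq}
f=4\theta\xi,\qquad w=A(q+3\xi).
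\end{equation}
In these unknowns, the weights $\ve/S$ and $SD^3$ become constant multiples of $\kappa\theta$ and $\kappa^2\theta$. Put
\[
\ell_\pm=\int_{\pm y>0}\kappa^2\theta^2(\kappa q+3\xi).
\]
Both $E_2$ and $\M_\pm$ are quadratic polynomials in $V$. We denote their symmetric bilinear parts by $E_2^{(2)}$ and $\M_\pm^{(2)}$, and their derivatives by a prime.

\begin{lemma}\label{l:est}
The following estimates hold:
\begin{gather}
[(0,E_2^{(2)}(\Phi,\tilde\Phi))]_\ve\lesssim\ve^{-1/2}|\Phi|_\ve|\tilde\Phi|_\ve,\qquad \ve\M^{(2)}_\pm(\Phi,\tilde\Phi)\lesssim|\Phi|_\ve|\tilde\Phi|_\ve,\label{bil}\\
E_2(V_\ve)=O(SA),\qquad \ve\M_\pm(V_\ve)=\tfrac{64}3+O(\ve|\log\ve|),\label{base}\\
\ve\M_\pm'(V_\ve)\Phi=\pm256\,\ell_\pm+O(\ve^{1/3}|\Phi|_\ve).\label{dM}
\end{gather}
The second derivatives of $f$ are not needed on the right of \eqref{dM}.
\end{lemma}

\begin{proof}
The quadratic part of $E_2$ is $f_y(w_t-3w)-(f+f_t)w_y$, so the first bound in \eqref{bil} follows from \eqref{sup}. The second follows from the Schwarz inequality and $\ve^{1/2}S\le D^{3/2}$.

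By symmetry, it remains to consider $y>0$. There $F^+$ and $F^+_y$ are $O(\theta)$, while $W^+$ and $W^+_y$ are $O(A)$. Also, $F^-$ and $F_y^-$ are $O(S)$, while $W^-$ and $W^-_y$ are $O(\ve)$. Since $v_{\pm c}$ are exact solutions, only cross terms contribute to $E_2(V_\ve)$, and they are $O(SA)$.

Next, $\mu=1+O(S)$, $\gamma=1+O(D)$ and $\partial_yF_\ve=-8\kappa\theta+O(S)$. Hence
\[
-\ve P(V_\ve)=256\kappa^3\theta^2+64\kappa^3\theta+O(\ve\theta).
\]
Using $\kappa$ as the variable, and $\int_0^1(128\kappa^2(1-\kappa)+32\kappa^2)\ud\kappa=64/3$, we get \eqref{base}. In the same way,
\begin{align*}
-\ve P'(V_\ve)\Phi={}&256\kappa^3\theta^2(q+3\xi)-(32\kappa^2\theta+16\kappa^2)f_y\\
&+\ve\,O\big(S^2|w_t|+S^2|w|+|f_y|+\theta|f|+\theta|f_t|\big).
\end{align*}
By the Schwarz inequality, the second line has integral $O(\ve^{1/2}|\log\ve|^{1/2}|\Phi|_\ve)$. In the first line we integrate by parts, using $(32\kappa^2\theta+16\kappa^2)_y=192\mu\kappa^2\theta^2$. The boundary term at $y=0$, and the replacement of $\mu$ by $1$, cost $O(\ve^{1/2}|\Phi|_\ve)$. What remains is the integral of $256\kappa^3\theta^2(q+3\xi)+768\kappa^2\theta^3\xi$, which is $256\ell_+$.
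\end{proof}

\section{Linearized equation}\label{s:lin}

The strength of each jet is a neutral mode of the linearization. We remove it by a damping term, which will vanish for the final solution. Fix a smooth $\Theta$ with $\Theta=0$ on $(-\infty,\frac14]$ and $\Theta=1$ on $[\frac34,\infty)$, and put $J_\ve=S^{-1}\partial_y\Theta(\kappa)$. Then
\begin{equation}\label{J}
\int_{\pm y>0}SJ_\ve=\pm1,\qquad[(0,J_\ve)]_\ve\lesssim\ve .
\end{equation}
From now on, in a formula depending on $y$, the index $\pm$ is the sign of $y$. Let
\[
L_\ve\Phi=\big(E_1(\Phi),\;E_2'(V_\ve)\Phi-J_\ve\,\M_\pm'(V_\ve)\Phi\big).
\]

\begin{proposition}\label{p:lin}
Let $\ve$ be sufficiently small and $\int_\R[k]_\ve^2\ud t<\infty$. Then $L_\ve\Phi=k$ has a unique solution with $\int_\R|\Phi|_\ve^2\ud t<\infty$, and
\[
\int_\R|\Phi|_\ve^2\ud t\lesssim\int_\R[k]_\ve^2\ud t .
\]
\end{proposition}

We take the Fourier transform in $t$, so that $\partial_t$ becomes $s=i\sigma$ with $\sigma\in\R$. For $\xi$ and $q$, a prime denotes $\partial_y$. Define
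\begin{align*}
\A_1={}&\xi''+2\mu(\theta-\kappa)\xi'+S(s^2+s)\xi+8\kappa\theta(q+2\xi),\\
\A_2={}&Tq-24\kappa\theta q-24\theta(1+s)\xi-16|\mu|\kappa^{-1}\Theta'(\kappa)\,\ell_\pm,
\end{align*}
where
\[
T=\partial_y^2+\mu(8\theta-2)\partial_y+S(s^2-3s)+(4S\theta-8\mu^2\kappa\theta)s-6S\theta .
\]
We use the norms
\begin{align*}
\|(\xi,q)\|_1^2&=\int\kappa\theta\big(|\xi'|^2+(1+S\sigma^2)|\xi|^2\big)+\int\kappa^2\theta\big(|q'|^2+(1+S\sigma^2)|q|^2\big),\\
\|(G,H)\|_0^2&=\int\kappa\theta S^{-1}|G|^2+\int\kappa^2\theta|H|^2 .
\end{align*}

\begin{lemma}\label{l:model}
Let $L_\ve\Phi=(g,h)$, and put $G=Sg/(4\theta)$ and $H=h/A-3G$. Then $\|(G,H)\|_0\asymp[(g,h)]_\ve$, and
\[
\|(G,H)-(\A_1,\A_2)\|_0\lesssim\ve^{1/3}\|(\xi,q)\|_1 .
\]
\end{lemma}

\begin{proof}
The equivalence follows from the definitions of the weights. Substituting \eqref{xiq}, we find
\[
G=\A_1+S\kappa(8\theta-2)\xi .
\]
By \eqref{pair}, the terms of $A^{-1}E_2'(V_\ve)\Phi$ which contain $w$ equal $T(q+3\xi)$. Those which contain $f$ equal
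\begin{multline*}
-12\gamma\theta(\xi'-2\mu\kappa\xi)-4\theta(6\mu\theta\gamma+\gamma_y)(1+s)\xi\\
=-12\mu\theta\xi'+24\kappa\theta\xi-24\theta^2(1+s)\xi+O(\mathcal E),
\end{multline*}
where $\mathcal E=S(|\xi|+|\xi'|+|\sigma\xi|)$. Here we used $\gamma=\mu+O(D)$ and $D\theta=S$. Moreover,
\[
T\xi=\A_1+4\mu\theta\xi'-8\kappa\theta s\xi-8\kappa\theta(q+2\xi)+O(\mathcal E).
\]
Adding these formulas gives
\[
A^{-1}E_2'(V_\ve)\Phi=3\A_1+Tq-24\kappa\theta q-24\theta(1+s)\xi+O(\mathcal E).
\]
Since $S\kappa\le\ve$, we have $\|(S\kappa\xi,\mathcal E)\|_0\lesssim\ve^{1/2}\|(\xi,q)\|_1$. The damping term is handled by \eqref{dM}, because $256J_\ve/(\ve A)=16\mu\kappa^{-1}\Theta'(\kappa)$.
\end{proof}

\begin{lemma}\label{l:apriori}
For all sufficiently small $\ve$ and all $\sigma\in\R$, every pair with $\|(\xi,q)\|_1<\infty$ satisfies $\|(\xi,q)\|_1\lesssim\|(\A_1,\A_2)\|_0$.
\end{lemma}

\begin{proof}
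Otherwise there is a sequence along which $\ve\to0$, $\|(\xi,q)\|_1=1$ and $\|(\A_1,\A_2)\|_0\to0$. Compactly supported functions are dense for $\|\cdot\|_1$, which justifies the integrations by parts below.

\emph{Step 1. Energy identity.} Multiply $\A_2$ by $-\kappa^2\theta\bar q$, integrate, and take the real part. The terms which are a real multiple of $s|q|^2$ disappear. Since $(\kappa^2\theta)_y=\mu\kappa^2\theta(6\theta-2)$, the terms with $q'\bar q$ give
\[
-2\operatorname{Re}\int\mu\kappa^2\theta^2q'\bar q=\int\kappa^2\theta^2\big(S+4\mu^2(\theta-\kappa)\big)|q|^2 .
\]
The total coefficient of $\kappa^2\theta^2|q|^2$ is therefore $4+16\kappa+3S+8S\kappa$.

For the coupling term we use
\begin{equation}\label{A1}
\kappa\theta\A_1=(\kappa\theta\xi')'+\kappa\theta S(s^2+s)\xi+8\kappa^2\theta^2(q+2\xi).
\end{equation}
Multiply the conjugate of \eqref{A1} by $3(1+s)\xi$. The number $(1+s)\overline{(s^2+s)}=|1+s|^2\bar s$ is purely imaginary, so
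\[
24\operatorname{Re}\int\kappa^2\theta^2(1+s)\xi\bar q=3\int\kappa\theta|\xi'|^2-48\int\kappa^2\theta^2|\xi|^2+o(1).
\]
The error is $o(1)$ uniformly in $\sigma$, thanks to the factor $S^{-1}$ in $\|\cdot\|_0$. Altogether,
\begin{multline}\label{energy}
\int\kappa^2\theta\big(|q'|^2+S\sigma^2|q|^2\big)+\int\kappa^2\theta^2(4+16\kappa)|q|^2+3\int\kappa\theta|\xi'|^2\\
\le48\int\kappa^2\theta^2|\xi|^2+C(|\ell_+|+|\ell_-|)+o(1).
\end{multline}

\emph{Step 2. The limit in a core.} By symmetry, consider $y>0$. Translate $y$ so that the point where $S=\ve$ becomes the origin. Then $\mu\to1$, $S\to0$ and $\kappa\to(1+e^{-2y})^{-1}$, locally uniformly. Along a subsequence, $(\xi,q)$ converges weakly in $H^1_{loc}$ and locally uniformly. In this step, $\kappa,\theta,\xi,q$ denote the limits, and $\langle\varphi\rangle=\int\kappa^2\theta^2\varphi$.

On the translated half-line, $\kappa\theta$ is uniformly small far from the origin. Hence $\int\kappa^2\theta^2|\xi|^2$ over this half-line converges to $\langle|\xi|^2\rangle$, and $\ell_+$ converges to $\ell=\langle\kappa q+3\xi\rangle$. Put
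\[
\mathcal B=\int\kappa^2\theta|q'|^2+\langle(4+16\kappa)|q|^2\rangle+3\int\kappa\theta|\xi'|^2-48\langle|\xi|^2\rangle .
\]
We claim that $\ell=0$, and that $\mathcal B>0$ unless $\xi=q=0$. We may assume that $\sigma$ converges or that $|\sigma|\to\infty$.

If $|\sigma|\to\infty$, divide $\A_2$ by $s$. Along the sequence, $S\sigma q\to0$ in $L^2_{loc}$, so in the limit $\kappa q+3\xi=0$. Thus $\ell=0$. Moreover $(4+16\kappa)|q|^2\ge20\kappa^2|q|^2=180|\xi|^2$, and the claim follows.

If $\sigma$ converges, the limit solves
\begin{gather}
(\kappa\theta\xi')'+8\kappa^2\theta^2(q+2\xi)=0,\label{lim1}\\
q''+(8\theta-2)q'-8\kappa\theta(s+3)q-24\theta(1+s)\xi=16\kappa^{-1}\Theta'(\kappa)\ell .\label{lim2}
\end{gather}
The function $\nu=\kappa-\theta=2\kappa-1$ satisfies $(\kappa\theta\nu')'=-16\kappa^2\theta^2\nu$. Testing \eqref{lim1} with $1$ and with $\nu$, we obtain $\langle q\rangle=-2\langle\xi\rangle$ and $\langle\nu q\rangle=0$. Hence $\langle\kappa q\rangle=-\langle\xi\rangle$ and $\ell=2\langle\xi\rangle$. Now test \eqref{lim2} with $\kappa^2\theta$. Its first two terms contribute $8\langle\nu q\rangle=0$, so
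\[
8(s+3)\langle\xi\rangle-24(1+s)\langle\xi\rangle=8\ell=16\langle\xi\rangle .
\]
This says that $(1+s)\langle\xi\rangle=0$. Therefore $\langle\xi\rangle=\ell=0$.

In the variable $\nu\in(-1,1)$,
\[
\int\kappa\theta|\xi'|^2-16\langle|\xi|^2\rangle=\frac14\int_{-1}^1\Big((1-\nu^2)^2|\xi_\nu|^2-4(1-\nu^2)|\xi|^2\Big)\ud\nu .
\]
This is nonnegative when $\langle\xi\rangle=0$, because the first nonzero eigenvalue of the Laplacian on the unit sphere of $\R^5$ is $4$. Thus $\mathcal B\ge0$. If $\mathcal B=0$, then $q=0$, and \eqref{lim2} gives $\xi=0$. The claim is proved.

\emph{Step 3. Conclusion.} By \eqref{energy} and lower semicontinuity, the values of $\mathcal B$ for the two cores have a nonpositive sum. So both limits vanish, and both sides of \eqref{energy} tend to $0$, as does $\int\kappa^2\theta^2|\xi|^2$. Direct differentiation gives
\[
\big(\mu\kappa\theta(\theta-\kappa)\big)_y\ge\tfrac12\kappa\theta-12\kappa^2\theta^2,\qquad-(\mu\kappa^2\theta)_y\ge2\kappa^2\theta-12\kappa^2\theta^2 .
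\]
Integrating against $|\xi|^2$ and $|q|^2$, we obtain the Hardy-type inequalities
\begin{equation}\label{hardy}
\int\kappa\theta|\xi|^2\lesssim\int\big(\kappa\theta|\xi'|^2+\kappa^2\theta^2|\xi|^2\big),\qquad
\int\kappa^2\theta|q|^2\lesssim\int\big(\kappa^2\theta|q'|^2+\kappa^2\theta^2|q|^2\big).
\end{equation}
Finally, testing \eqref{A1} with $\bar\xi$ and taking the real part shows that $\int\kappa\theta S\sigma^2|\xi|^2\to0$. Hence $\|(\xi,q)\|_1\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lin}]
Fix $\ve$ and $\sigma$, and consider the weak form of $-(\kappa\theta\A_1,\kappa^2\theta\A_2)$. By \eqref{hardy}, the sum of the right-hand sides in \eqref{hardy} is a coercive form on the space with the norm $\|\cdot\|_1$. The weak form differs from it by terms of finite rank, and by lower-order terms with an additional factor $\theta$ or $S$. These factors vanish as $|y|\to\infty$, so the difference is compact. Thus the operator is Fredholm of index zero, and by Lemma \ref{l:apriori} it is invertible.

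By Lemma \ref{l:model} and a Neumann series, $L_\ve\Phi=k$ is uniquely solvable at each frequency, with $\|(\xi,q)\|_1\lesssim[k]_\ve$. The solution operator is continuous in $\sigma$.

It remains to bound the second derivatives. The first equation gives $\int\kappa\theta|\xi''-S\sigma^2\xi|^2\lesssim[k]_\ve^2$. Integration by parts shows that this integral equals
\[
\int\kappa\theta\big(|\xi''|^2+2S\sigma^2|\xi'|^2+S^2\sigma^4|\xi|^2\big)-\sigma^2\int(\kappa\theta S)_{yy}|\xi|^2 .
\]
The last term is already controlled, since $(\kappa\theta S)_{yy}=O(\kappa\theta S)$. Plancherel's theorem completes the proof.
\end{proof}

\section{Construction of singular solutions}\label{s:ex}

We now let $\ve$ vary slowly with $t$. Let $\mathcal K$ be the set of $n\in C^4(\R)$ such that $|n^{(i)}|\le\frac12$ for $i\le4$ and $n^{(4)}$ has Lipschitz constant at most $\frac12$. It is convex, and compact in $C^4_{loc}(\R)$. Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ for $t\le0$ and $\zeta=0$ for $t\ge1$. For $n\in\mathcal K$ and a large $m_0$, put
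\begin{gather*}
m(t)=m_0+\frac34\int_t^\infty\zeta(1+n)\ud t',\qquad\ve(t)=\frac1{m(t)},\\
V_0(t,\cdot)=V_{\ve(t)},\qquad M_\pm=\frac{64}3m\pm\frac b{2\pi}.
\end{gather*}
Then $m\asymp m_0+\max(-t,0)$, and $\partial_t^i\ve=O(\ve^2)$ for $1\le i\le5$. We first solve, for all $t\in\R$, the modified system
\begin{equation}\label{mod}
\N(V):=\Big(E_1(V),\;E_2(V)-\big(\M_\pm(V)-M_\pm\big)J_{\ve(t)}\Big)=0 .
\end{equation}

\begin{lemma}\label{l:mod}
If $m_0$ is large, depending on $b$, then for every $n\in\mathcal K$ system \eqref{mod} has a solution $V=V_0+\Phi$ such that
\begin{equation}\label{size}
|\partial_t^i\Phi|_{\ve(t)}\lesssim\ve(t)^{3/4}\qquad(t\in\R,\ i\le2).
\end{equation}
The map $n\mapsto V$ is continuous from $\mathcal K$ into $H^1_{loc}(\R^2)$. If $b=0$, then $V$ is odd in $y$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$, to be chosen before $m_0$. For $j\in\mathbb Z$ put $I_j=((j-2)\Lambda,(j+2)\Lambda)$ and $\ve_j=\ve(j\Lambda)$. For large $m_0$ we have $\ve/\ve_j=1+O(\Lambda\ve_j)$ on $I_j$. Define
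\[
\|\Phi\|=\sup_j\ve_j^{-3/4}\Big(\sum_{i\le3}\int_{I_j}|\partial_t^i\Phi|_{\ve_j}^2\ud t\Big)^{1/2},
\]
and define $\|k\|$ in the same way with $[\,\cdot\,]_{\ve_j}$. Different $n$ give equivalent norms. By the Sobolev inequality in $t$, a bound on $\|\Phi\|$ implies \eqref{size}. Write
\[
\N(V_0+\Phi)=\N(V_0)+\mathcal L\Phi+\mathcal Q(\Phi,\Phi),
\]
where $\mathcal L$ is linear and $\mathcal Q$ is bilinear.

\emph{The error.} For $l\ge1$ we have $(\ve\partial_\ve)^lF_\ve=O(\kappa\theta)$ and $(\ve\partial_\ve)^lW_\ve=O(A)$, and the same holds for their $y$-derivatives. Hence
\begin{equation}\label{slow}
|\partial_t^i(V_0-V_{\ve_j})|_{\ve_j}\le C_\Lambda\ve_j\qquad\text{on }I_j,\quad i\le3 .
\end{equation}
The same bounds and \eqref{base} give
\[
E_1(V_0)=O(\ve\kappa\theta),\qquad E_2(V_0)=O(DA),\qquad\M_\pm(V_0)-M_\pm=O(|\log\ve|+|b|).
\]
These estimates also hold for three $t$-derivatives. Indeed, a $t$-derivative gains a factor $\ve$, while each single term is $O(A)$ in $E_2$ and $O(1/\ve)$ in $\M_\pm-M_\pm$. Since $\int SD^5A^2\lesssim\ve^2\int\theta$, we obtain with \eqref{J}
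\begin{equation}\label{e1}
\|\N(V_0)\|\le C_\Lambda(1+|b|)\,m_0^{-1/8}.
\end{equation}

\emph{The quadratic term.} By \eqref{bil}, \eqref{J} and the Leibniz rule,
\begin{equation}\label{e2}
\|\mathcal Q(\Phi,\tilde\Phi)\|\le C_\Lambda m_0^{-1/4}\|\Phi\|\|\tilde\Phi\| .
\end{equation}

\emph{The linear term.} Take a partition of unity $\eta_j(t)$ supported in $|t-j\Lambda|<\Lambda$. Take $\tilde\eta_j\in C_c^\infty(I_j)$ equal to $1$ on the support of $\eta_j$. We choose these functions with derivatives of size $O(1/\Lambda)$. Put
\[
\mathcal Pk=\sum_j\tilde\eta_j\Phi_j,\qquad\Phi_j=L_{\ve_j}^{-1}(\eta_jk).
\]
Since $L_{\ve_j}$ commutes with $\partial_t$, Proposition \ref{p:lin} gives $\|\mathcal Pk\|\le C\|k\|$, with $C$ independent of $\Lambda$. Moreover,
\[
\mathcal L\mathcal Pk-k=\sum_j\Big([L_{\ve_j},\tilde\eta_j]\Phi_j+(\mathcal L-L_{\ve_j})(\tilde\eta_j\Phi_j)\Big).
\]
The commutator consists of derivatives of $\tilde\eta_j$ multiplied by the following terms, with $\ve=\ve_j$. In the first component they are $f$ and $f_t$. In the second they are
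\[
Sw,\qquad Sw_t,\qquad w\,\partial_yF_\ve,\qquad f\,\partial_yW_\ve,\qquad J_\ve\int_{\pm y>0}\big(S^2w+2(\partial_yF_\ve+\mu F_\ve)f\big).
\]
Each has $[\,\cdot\,]_\ve$-norm $O(|\Phi_j|_\ve)$. The operator $\mathcal L-L_{\ve_j}$ consists of the bilinear terms of \eqref{bil} with one argument $V_0-V_{\ve_j}$, and of the term $(J_{\ve_j}-J_{\ve(t)})\M_\pm'(V_{\ve_j})$. By \eqref{bil}, \eqref{dM} and \eqref{slow}, its norm is at most $C_\Lambda\ve_j^{1/2}$. Therefore
\begin{equation}\label{e3}
\|\mathcal L\mathcal Pk-k\|\le\big(C\Lambda^{-1}+C_\Lambda m_0^{-1/2}\big)\|k\| .
\end{equation}

Fix $\Lambda$ large, and then $m_0$ large. By \eqref{e1}--\eqref{e3}, the map $k\mapsto k-\N(V_0+\mathcal Pk)$ is a contraction of the unit ball, uniformly in $n$. Its fixed point gives the solution $\Phi=\mathcal Pk$. If $b=0$, the map commutes with the reflection, so $V$ is odd.

The estimate used for $\mathcal L-L_{\ve_j}$ also shows that $L_\ve$, and hence $L_\ve^{-1}$, is norm continuous in $\ve>0$. So the restriction of our map to $I_j$ depends continuously on the restrictions of $k$ and $n$ to a bounded interval. Thus each Picard iterate depends continuously on $n$ in the norm over $I_j$. By uniform convergence, so does the fixed point.
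\end{proof}

\begin{lemma}\label{l:reg}
The velocity $u$ which corresponds to this solution satisfies
\begin{equation}\label{point}
r|u-U_{\ve(t)}|\lesssim\ve^{1/4}D^{-1/2}.
\end{equation}
The functions $\chi$ and $\Omega$ are smooth wherever $J_{\ve(t)}$ vanishes locally, including the axis. Finally, $R(t,0)-16$ and its first five derivatives are $O(\ve^{1/4})$.
\end{lemma}

\begin{proof}
By \eqref{sup} and \eqref{size}, for $i\le2$,
\begin{equation}\label{fw}
|\partial_t^if|+|\partial_t^if_y|\lesssim\ve^{1/4}S^{1/2},\qquad|w|\lesssim\ve^{3/4}S^{-1/2}D^{-3/2}.
\end{equation}
Together with $\partial_tF_{\ve(t)}=O(\ve\kappa\theta)$, this gives \eqref{point} for the polar component, and for the radial component where $S\ge\ve$. Where $S\le\ve$, we integrate
\[
(f_y/S)_y=-Sw-f_{tt}-f_t-E_1(V_0)
\]
from the point $S=\ve$. We get $f_y/S=O(\ve^{-1/4})$, which completes \eqref{point}.

Thus $u$ and $\chi$ are locally bounded, and $\chi,\Omega\in H^1_{loc}(\R^5\setminus\{0\})$. The axis has zero capacity in $\R^5$, so $-\Delta_5\chi=\Omega$ and $\Delta_5\Omega=u\cdot\nabla\Omega$ hold across it. Elliptic bootstrapping gives smoothness.

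For $|y|\le2$ we have $J_\ve=0$. There $(F-4\mu,W)$ is $O(\ve^{1/4})$ and solves a uniformly elliptic system, linear apart from the bounded coefficients $F_y$ and $Z$. By bootstrapping, all its derivatives are $O(\ve^{1/4})$ for $|y|\le1$. It remains to note that $R=16$ for $V=(4\mu,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
By Lemma \ref{l:reg}, the map $n\mapsto R(\cdot,0)/16-1$ sends $\mathcal K$ into itself when $m_0$ is large. It is continuous by Lemma \ref{l:mod} and the uniform bounds on derivatives for $|y|\le1$. The Schauder--Tychonoff theorem gives a fixed point $n$. For this $n$,
\[
\frac{\ud}{\ud t}M_\pm=-16(1+n)=-R(t,0)\qquad\text{for }t\le0 .
\]
Put $\lambda_\pm=\M_\pm(V)-M_\pm$. By \eqref{balance}, \eqref{J} and \eqref{mod}, we have $\lambda_\pm'=-\lambda_\pm$ for $t<0$. By Lemma \ref{l:est}, $\lambda_\pm$ grows at most polynomially as $t\to-\infty$. Hence $\lambda_\pm=0$ for $t<0$. So $u$ is a smooth solution in $B_1\setminus\{0\}$, and $\pi(\M_+-\M_-)=b$.

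Since $n=O(m^{-1/4})$, we get $m=\frac34|t|+O(|t|^{3/4})$ as $t\to-\infty$. By \eqref{pair}, the radial and polar components of $rU_\ve$ are
\[
8\mu^2\kappa/D-4\theta\qquad\text{and}\qquad-4\mu\,\theta^{1/2}D^{-1/2}.
\]
Considering separately the ranges $S\le\ve$, $\ve\le S\le\frac12$ and $S\ge\frac12$, we find, for small $\ve$,
\begin{equation}\label{Usize}
r|U_\ve|\asymp\kappa/D+D^{-1/2},\qquad|\ve\partial_\ve U_\ve|\lesssim|U_\ve|,\qquad\max r|U_\ve|=\frac{8+o(1)}\ve .
\end{equation}
So we may replace $\ve(t)$ by $4/(3|t|)$ in \eqref{point}, with a relative error $O(|t|^{-1/4})$. This proves \eqref{asym} and \eqref{six}. In particular $u\in L^2_{loc}(B_1)$, and Lemma \ref{l:force} gives \eqref{NS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{six}, $u\in L^q_{loc}$ for $q<3$. Thus $b\delta_0e_1-\dv(u\otimes u)\in W^{-1,q}_{loc}$ for $q<3/2$, and interior estimates for the Stokes system give $u\in W^{1,q}_{loc}$. By \eqref{Usize}, $|u|\gtrsim1/(\ve r)$ on a subset of $B_{2r}\setminus B_r$ of volume comparable to $\ve r^3$. Since $\ve^{-2}\to\infty$ as $r\to0$, the field $u$ is not in weak $L^3$.
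\end{proof}

\section{The threshold for removable singularities}

We first check the last assertion of Theorem \ref{th:rem}.

\begin{lemma}\label{l:sign}
For $b=0$ and large $m_0$, the solution constructed above belongs to $\mathcal S$.
\end{lemma}

\begin{proof}
The pair $V$ is odd in $y$, so we must show that $\Omega\ge0$ for $y>0$. We use the solution of \eqref{mod} for all $t\in\R$. By \eqref{fw}, $|w|/A\lesssim\ve^{3/4}/(\kappa\theta^{1/2})$. Hence $W>0$ where $\ve^2/16\le S\le\ve^{1/3}$.

Consider a ball of $\R^5$ of radius $\ve r$, centred on the axis at distance $r$ from the origin. There $|w|/A\lesssim\ve^{5/4}r/\rho$. So $\Omega$ agrees with the constant $32\ve^{-2}r^{-3}$ up to a relative error $O(\ve^{1/4})$ in the mean square. Also $\Delta_5\Omega=u\cdot\nabla\Omega$ there, with $|u|\lesssim1/(\ve r)$. By the interior $L^2$--$L^\infty$ estimate, $\Omega>0$ on the ball of half the radius. This covers the region $S\le\ve^2/16$.

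Where $S\ge\ve^{1/3}$, the function $W$ is bounded, $J_\ve=0$, and $a=4+O(\ve^{1/12})$ by \eqref{point}. Therefore
\[
(\Delta_5-u\cdot\nabla)r^{-4}=4(1-a)r^{-6}<0 .
\]
For $\delta>0$, the supersolution $\Omega+\delta r^{-4}+\delta$ is positive on the boundary of this region, and for $r$ near $0$ and near $\infty$. So it is nonnegative, and we let $\delta\to0$.
\end{proof}

From now on, $u$ is as in Theorem \ref{th:rem}. After a dilation, it is smooth for $0<r\le1$. Put $K(t)=(1+|t|)^\alpha$; constants may now depend on $u$. The flux of $u$ through spheres vanishes by \eqref{alpha}, so $u$ has the form \eqref{chi}. Here $\chi$ is odd in $z$ and $z\Omega\ge0$. Since $F_\mu=a=O(K)$, we have $\chi=O(K/r)$.

Test $-\Delta_5\chi=\Omega$ with $z$ times a radial cut-off. This shows that the integral of $z\Omega$ over a dyadic shell of $\R^5$ is $O(Kr^3)$. Let $B^+$ be the upper unit half-ball of $\R^5$, and let $\chi_1$ be the Green potential of $\Omega1_{B^+}$ in the half-space, extended as an odd function. The mean of $|\chi_1|$ over a dyadic shell is $O(K/r)$. Hence $\chi-\chi_1$ has a removable singularity: it is odd and harmonic in the unit ball. Define
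\[
I(t)=r^2+r^2\int_{B^+}\frac{z'\,\Omega(x')}{(r+|x'|)^5}\ud x',\qquad r=e^t .
\]
Then $I\lesssim K$, and $I(t)\asymp I(t')$ if $|t-t'|\lesssim1$. Since $a(t,0)=r^2\chi_z|_{z=0}$, the formula for the Poisson kernel gives
\begin{equation}\label{alow}
a(t,0)\ge c_1I(t)-Ce^{2t}\qquad(t\le-1),
\end{equation}
with $c_1>0$.

Put $u^t(x)=e^tu(e^tx)$, $\Omega^t(x)=e^{3t}\Omega(e^tx)$ and $\Sigma_l=\{x\in\R^3:e^{-l}<|x|<e^l\}$. By the standard bounds for the Green function, for fixed $l<l'\le3$ and $t\le-4$,
\begin{equation}\label{far}
u^t=u^t_{l'}+O(I(t))\qquad\text{in }\Sigma_l,
\end{equation}
where $u^t_{l'}$ is the Biot--Savart velocity of $\rho\Omega^t1_{\Sigma_{l'}}e_\vartheta$.

\begin{lemma}\label{l:local}
Let $1<p\le2$ and $t\le-4$. Then
\begin{equation}\label{Lp}
\int_{\Sigma_2}|u^t|^p\le C_pI(t)K(t)^{p-1}.
\end{equation}
If $\|u^t\|_{L^p(\Sigma_2)}\le N$, then
\begin{equation}\label{loc}
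\sup_{\Sigma_1}|\Omega^t|+\sup_{\Sigma_{1/2}}|u^t|\le C_{p,N}I(t).
\end{equation}
\end{lemma}

\begin{proof}
Split $\Omega^t1_{\Sigma_3}=\Omega_1+\Omega_2$ according to $|\mu|\ge\frac12$ or $|\mu|<\frac12$. The field
\[
Y=e_1\int_\rho^\infty\rho'\,\Omega_1\ud\rho'-e_\rho\int_z^\infty\rho\,\Omega_2\ud z'
\]
has compact support, because $\Omega_2$ is odd in $z$. It satisfies $\|Y\|_{L^1}\lesssim I(t)$ and $\curl Y=\rho(\Omega_1+\Omega_2)e_\vartheta$. So $u_3^t$ is the Leray projection of $Y$. This projection is of weak type $(1,1)$, and \eqref{far} gives $|\{x\in\Sigma_2:|u^t|>\lambda\}|\lesssim I(t)/\lambda$. Since $u^t=O(K)$ in $\Sigma_2$, we obtain \eqref{Lp}.

For \eqref{loc} we use Moser's iteration with cut-offs supported on well-chosen spheres, a device taken from \cite{BS,AD}. Let $\beta\ge2$ and $\varphi=|\Omega^t|^{\beta/2}$, and let $\eta$ be a radial cut-off with $0\le\eta\le1$. Test the equation for $\Omega^t$ with $\eta^2|\Omega^t|^{\beta-2}\Omega^t$ in $\R^3$. The term $2\rho^{-1}\partial_\rho$ gives an integral over the axis with a favourable sign, and $\rho^{-1}\partial_\rho\eta=\eta'/r$. Hence, uniformly in $\beta$,
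\[
\int_{\R^3}\eta^2|\nabla\varphi|^2\lesssim\int_{\R^3}\big(|\nabla\eta|^2+|\nabla\eta|+|u^t||\nabla\eta|\big)\varphi^2 .
\]
Let $1\le l<l+\delta\le2$. In each component of $\Sigma_{l+\delta}\setminus\Sigma_l$, at least half of the spheres satisfy $\|u^t\|_{L^p}\lesssim N\delta^{-1/p}$. Choose $\eta$ so that $\nabla\eta=O(1/\delta)$ vanishes off these spheres. On each of them, the two-dimensional Gagliardo--Nirenberg inequality bounds the integral of $|u^t|\varphi^2$ by
\[
CN\delta^{-1/p}\|\varphi\|_{H^1}^{2/p}\|\varphi\|_{L^2}^{2-2/p}.
\]
Since $p>1$, Young's inequality gives, for some exponent $d=d(p)$,
\[
\int_{\Sigma_l}|\nabla\varphi|^2\le\frac12\int_{\Sigma_{l+\delta}}|\nabla\varphi|^2+C_{p,N}\,\delta^{-d}\int_{\Sigma_{l+\delta}}\varphi^2 .
\]
The usual iteration over $l$ removes the first term on the right. Moser's iteration, with the usual lowering of the exponent, then yields
\[
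\sup_{\Sigma_1}|\Omega^t|\le C_{p,N}\|\Omega^t\|_{L^{1/3}(\Sigma_2)} .
\]
The last norm is $O(I(t))$ by H\"older's inequality, because $\int_{\Sigma_2}|z|\rho^2|\Omega^t|\lesssim I(t)$ and $(|z|\rho^2)^{-1/2}\in L^1(\Sigma_2)$. The bound on $u^t$ follows from \eqref{far} with $l'=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rem}]
The last assertion follows from Lemma \ref{l:sign}. For the first, put $\M=\M_+$. At $y=0$ we have $Z=W=0$ and $W_y\ge0$. So \eqref{balance} gives
\begin{equation}\label{mono}
\frac{\ud}{\ud t}\M(t)\le-a(t,0)^2 .
\end{equation}
Using $SW=-(a_y+Z_t)$ and $Sa_t=Z_y-Sa$, and integrating by parts in $y$, we find
\begin{align*}
\M={}&(3-\partial_t)\Big(a(t,0)-\int_0^\infty(2\mu Sa+SZ_t)\Big)-\frac12a(t,0)^2\\
&+\int_0^\infty\mu(2Sa^2-Z^2)+(\partial_t-1)\int_0^\infty SaZ .
\end{align*}
Average this identity over $(t-1,t)$ with a smooth nonnegative weight, and move the $t$-derivatives onto the weight. The linear terms are $O(K)$. The quadratic integrals are $O(\int_{\Sigma_1}|u^t|^2)$. By \eqref{mono} and \eqref{Lp},
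\begin{equation}\label{Mup}
\M(t)\le CK(t)\big(1+I(t)\big).
\end{equation}

Fix $\beta>0$ with $2\beta<1-\alpha$. Suppose that $I(t)\ge|t|^{-\beta}$ for all $t\le t_1$. Decreasing $t_1$, we have $a(t,0)\gtrsim I(t)$ by \eqref{alow}. As $t\to-\infty$, the function $X(t)=\int_t^{t_1}I^2\ud t'$ satisfies $X\gtrsim|t|^{1-2\beta}$, so $K=o(X)$. Then \eqref{mono} and \eqref{Mup} give $X\lesssim|t|^\alpha I$, that is,
\[
(1/X)'=I^2/X^2\gtrsim|t|^{-2\alpha}.
\]
Integration over $(2t,t)$ yields $X\lesssim|t|^{2\alpha-1}$. This is impossible, because $2\alpha-1<\alpha<1-2\beta$.

Hence there are $t_j\to-\infty$ with $I(t_j)<|t_j|^{-\beta}$. Apply Lemma \ref{l:local} with $p=1+\beta$. By \eqref{loc} and interior regularity, $u^{t_j}\to0$ with all derivatives near the unit sphere. So $\M(t_j)\to0$. By \eqref{mono} and \eqref{alow}, $I$ is square integrable near $-\infty$. Since $I$ has comparable values at nearby points, $I(t)\to0$ as $t\to-\infty$.

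It remains to pass from the scales $t_j$ to all scales. By the maximum principle for $\Omega$,
\begin{equation}\label{mp}
|\Omega|\le e^{-3t}\max_y|W(t,y)|+C\qquad\text{for }e^t\le r\le1 .
\end{equation}
Suppose that $\max_y|W(t,y)|\le1$ for some $t\le t_2\le-7$. By \eqref{mp}, $\Omega^{t+3}$ is bounded in $\Sigma_3$, and by \eqref{far}, $u^{t+3}$ is bounded in $\Sigma_2$. Both bounds are independent of $t$. So \eqref{loc} gives
\[
\max_y|W(t+3,y)|+\sup_{\Sigma_{1/2}}|u^{t+3}|\le CI(t+3),
\]
and this is at most $1$ if $t_2$ is sufficiently negative. By \eqref{mp}, the bound $|W|\le1$ holds on $[t_j,t_j+3]$ for large $j$. By induction it holds for all $t\le t_2$. Consequently $|x||u(x)|\lesssim I(\log|x|)\to0$ as $x\to0$, and the criterion of Kim and Kozono \cite{KK} shows that the singularity is removable.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AD} D. Albritton, H. Dong, Regularity properties of passive scalars with rough divergence-free drifts, Arch. Ration. Mech. Anal. 247 (2023).
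\bibitem{BS} P. Bella, M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, Comm. Pure Appl. Math. 74 (2021), 453--477.
\bibitem{BP} Z. Bradshaw, D. Palmer, Singular stationary Navier--Stokes flows: examples and stability, arXiv:2606.22291.
\bibitem{BW} Z. Bradshaw, W. Wang, Asymptotic stability for the 3D Navier--Stokes equations in $L^3$ and nearby spaces, arXiv:2409.12918.
\bibitem{CK} M. Cannone, G. Karch, Smooth or singular solutions to the Navier--Stokes system?, J. Differential Equations 197 (2004), 247--274.
\bibitem{CH} A. Cheskidov, H. Hou, On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations, arXiv:2603.03666.
\bibitem{ChK} H. J. Choe, H. Kim, Isolated singularity for the stationary Navier--Stokes system, J. Math. Fluid Mech. 2 (2000), 151--184.
\bibitem{CJ} K. Choi, I.-J. Jeong, On vortex stretching for anti-parallel axisymmetric flows, arXiv:2110.09079.
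\bibitem{DE} R. H. Dyer, D. E. Edmunds, Removable singularities of solutions of the Navier--Stokes equations, J. London Math. Soc. (2) 2 (1970), 535--538.
\bibitem{KP} G. Karch, D. Pilarczyk, Asymptotic stability of Landau solutions to Navier--Stokes system, Arch. Ration. Mech. Anal. 202 (2011), 115--131.
\bibitem{KK} H. Kim, H. Kozono, A removable isolated singularity theorem for the stationary Navier--Stokes equations, J. Differential Equations 220 (2006), 68--84.
\bibitem{KT} H. Kwon, T.-P. Tsai, On bifurcation of self-similar solutions of the stationary Navier--Stokes equations, arXiv:2011.02800.
\bibitem{Lan} L. D. Landau, A new exact solution of the Navier--Stokes equations, Dokl. Akad. Nauk SSSR 43 (1944), 286--288.
\bibitem{LLY} L. Li, Y. Y. Li, X. Yan, Homogeneous solutions of stationary Navier--Stokes equations with isolated singularities on the unit sphere, I and III, arXiv:1609.08197 and arXiv:1901.08218.
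\bibitem{LZZ} Y. Y. Li, J. Zhang, T. Zhang, Asymptotic stability of Landau solutions to Navier--Stokes system under $L^p$-perturbations, arXiv:2012.14211.
\bibitem{MT} H. Miura, T.-P. Tsai, Point singularities of 3D stationary Navier--Stokes flows, J. Math. Fluid Mech. 14 (2012), 33--41.
\bibitem{Sch} W. Schneider, Decay of momentum flux in submerged jets, J. Fluid Mech. 154 (1985), 91--110.
\bibitem{Sh} V. L. Shapiro, Isolated singularities for solutions of the nonlinear stationary Navier--Stokes equations, Trans. Amer. Math. Soc. 187 (1974), 335--363.
\bibitem{SZ} Y. Shi, L. Zhang, Rigidity of Landau solution in the rotated self-similar class, arXiv:2609.24261.
\bibitem{Sv} V. \v Sver\'ak, On Landau's solutions of the Navier--Stokes equations, J. Math. Sci. 179 (2011), 208--228.
\bibitem{Zh} X. Zhao, Compactly supported finite-energy stationary solutions of the three-dimensional Navier--Stokes equations, arXiv:2608.17383.
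\end{thebibliography}

\end{document}
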